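\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{nota*}{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\go}[1]{\rightsquigarrow_{#1}}

\title[Global controllability of water waves]{Global controllability of the water-wave equations with surface tension}
\author{Claude}
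\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the control of periodic gravity-capillary water waves, in dimension two or three, by an external pressure supported in a given open part of the free surface. We prove that any two smooth states with the same volume, whose free surfaces are graphs, can be joined exactly in any prescribed time. The states may be arbitrarily large and the control region arbitrarily small. In particular, no geometric control condition is needed in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\in\{1,2\}$ and $\T^d=(\R/2\pi\Z)^d$. We study a horizontally periodic layer of incompressible, inviscid liquid in irrotational motion over a flat bottom. At time $t$ it fills the $(d+1)$-dimensional domain
$$
\Omega(t)=\{\,(x,y)\in\T^d\times\R\,:\,-h<y<\eta(t,x)\,\}.
$$
The velocity potential $\phi$ and the pressure $\mathcal P$ of the liquid satisfy
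$$
\Delta_{x,y}\phi=0,\qquad \partial_t\phi+\frac12|\nabla_{x,y}\phi|^2+\mathcal P+gy=0\quad\text{in }\Omega(t),
$$
with $\phi_y=0$ on $y=-h$. The free surface moves with the liquid and carries surface tension. Writing $\nabla=\nabla_x$, this means that on $y=\eta$
$$
\partial_t\eta=\phi_y-\nabla\eta\cdot\nabla\phi,\qquad \mathcal P=P-\kappa H(\eta),\qquad
H(\eta)=\dv\bigg(\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\bigg).
$$
The depth $h$, the gravity $g$ and the surface tension coefficient $\kappa$ are fixed positive numbers. The external pressure $P=P(t,x)$ is the control.

Given a non-empty open set $\omega\subset\T^d$, a time $T>0$ and two configurations of the liquid, the controllability problem asks for a pressure such that:
\begin{enumerate}[i)]
\item $P(t,\cdot)$ is supported in $\omega$ for all $t$;
\item the solution issued from the first configuration exists up to time $T$, and equals the second one at that time.
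\end{enumerate}
The two configurations must have the same volume. The question is whether there is any other obstruction.

The linearized problem was studied by Reid and Russell \cite{RR} and Reid \cite{Reid}. For the nonlinear equations with $d=1$, Alazard, Baldi and Han-Kwan \cite{ABHK} proved that sufficiently small states can be joined in any time and from any $\omega$. Zhu \cite{Zhu} extended this to higher dimensions under the \emph{geometric control condition}, which requires every straight line of $\T^d$ to meet $\omega$. He also showed that this condition is necessary for the equations linearized at rest, on $\T^2$ and in infinite depth. Further small-data results for $d=1$ are due to Haus and Pasquali \cite{HP} (variable bottom or constant vorticity) and to Wan and Yang \cite{WY} (hydroelastic waves).

To reach larger data, Alazard \cite{Alazard} proposed to damp the wave first and to apply the local result afterwards, as Dehman, Lebeau and Zuazua \cite{DLZ} did for semilinear wave equations. He proved for $d=1$ that a localized feedback makes the energy decay exponentially, as long as the solution stays regular and $\eta$ satisfies explicit bounds (see Ding and Zhao \cite{DZ} for constant vorticity). This approach needs a long time. It also leaves open whether a large solution stays regular while it is being damped.

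We prove that, among smooth graphs, the volume is the only obstruction. This goes beyond the results above in three respects.
\begin{enumerate}[i)]
\item There is no restriction on the height, the slope or the velocity of the two waves. No bound on the solution is assumed: the pressure that we construct keeps it regular.
\item The time of control is arbitrary. It does not grow with the size of the data.
\item The set $\omega$ is arbitrary, also for three-dimensional waves. The geometric obstruction present in the linearized equations therefore disappears for the nonlinear ones.
\end{enumerate}

\section{Main result}

We use the formulation of Zakharov \cite{Zakharov} and Craig--Sulem \cite{CS}. Set $\psi=\phi|_{y=\eta}$ and define the Dirichlet to Neumann operator by
\begin{equation}\label{DN}
G(\eta)\psi=(\phi_y-\nabla\eta\cdot\nabla\phi)|_{y=\eta}.
\end{equation}
The equations become
\begin{equation}\label{WW}
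\left\{
\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi+g\eta+N(\eta)\psi-\kappa H(\eta)=-P,
\end{aligned}
\right.
\end{equation}
where
\begin{equation}\label{N}
N(\eta)\psi=\frac12|\nabla\psi|^2-\frac12\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{1+|\nabla\eta|^2}.
\end{equation}

\begin{defi}[States]
A state is a pair $u=(\eta,\psi)$ of real-valued functions in $C^\infty(\T^d)$ such that $\eta>-h$ and $\int\eta\,dx=0$. Two pairs are identified when they differ by the addition of a constant to $\psi$.
\end{defi}

The condition on the mean of $\eta$ fixes the volume. A constant added to $\psi$ does not change the velocity. Accordingly we solve the second equation of \eqref{WW} modulo functions of $t$ alone. Adding a suitable function of $t$ to $\psi$ then gives a true solution, with the same pressure $P$.

\begin{theo}\label{T}
Let $d\in\{1,2\}$, let $\omega\subset\T^d$ be a non-empty open set, and let $T>0$ and $s\ge7$. For any two states $u_{in}$ and $u_{final}$ there exists a pressure $P\in C^0([0,T];H^s(\T^d))$, supported in $[0,T]\times\omega$, such that \eqref{WW} has a unique solution
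$$
u=(\eta,\psi)\in C^0\big([0,T];H^{s+\frac12}(\T^d)\times H^s(\T^d)\big),\qquad \eta>-h,
$$
with $u(0)=u_{in}$, and this solution satisfies $u(T)=u_{final}$.
\end{theo}

\begin{rema}
$i)$ With $u_{final}=0$, every smooth wave can be brought exactly to rest. With $u_{in}=0$, every smooth wave can be produced from still water.

$ii)$ The index $s$ is arbitrarily large, but the pressure depends on it. We do not estimate the size of $P$, and we do not treat data of finite regularity. The proof uses $\kappa>0$ in an essential way.
\end{rema}

\subsection{About the Cauchy problem}
The local theory for $P=0$ is well known; see \cite{ABZ,Lannes} and the references there. We need it for large periodic data and with a pressure. Appendix~\ref{A:Cauchy} proves the following version, together with the uniqueness assertion of Theorem~\ref{T}.

\begin{prop}\label{P:Cauchy}
Let $u_0$ be a state and $P\in C^\infty([0,T]\times\T^d)$. Then \eqref{WW} has a unique smooth solution with $u(0)=u_0$ for small times. It can be continued within $[0,T]$ as long as it is bounded in $H^{17/2}\times H^8$ and $\eta+h$ is bounded below by a positive constant.
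\end{prop}

\subsection{Strategy of the proof}
There are three steps.

\smallbreak
\textbf{First step.} We prove that any state can be brought close to any other in a short time (Section~\ref{S:app}). A pressure impulse adds to $\psi$ a function $f\in C_c^\infty(\omega)$. Add $\Lambda f$ with $\Lambda$ large, let the liquid move freely during the time $\Lambda^{-2}$, and subtract $\Lambda f$. The surface has hardly moved, but $\psi$ has changed by about $-N(\eta)f$. Outside $\omega$,
$$
-N(\eta)f=\frac12\frac{(G(\eta)f)^2}{1+|\nabla\eta|^2}.
$$
This is Bernoulli's suction, and it acts on the whole surface because $G(\eta)$ is nonlocal. By a Runge approximation argument it can be made close to any positive function. Since $\psi$ only matters modulo constants, positivity is no restriction. Thus a pressure localized in $\omega$ can imitate an impulse applied anywhere. The singular limits involved are justified by a stability inequality, proved in Section~\ref{S:stab}.

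Producing new directions from large controls and a quadratic term is the idea of Agrachev and Sarychev \cite{AS}. We use it through successive small-time limits, as in \cite{GHM}; see \cite{Ner} for a recent use in exact controllability. Glass, Kolumb\'an and Sueur \cite{GKS} combined impulsive controls, the Bernoulli pressure and harmonic approximation to steer a rigid body in a perfect fluid. There the object to be steered has finitely many degrees of freedom.

\smallbreak
\textbf{Second step.} If $\omega$ satisfies the geometric control condition, the first step brings us within reach of \cite{ABHK,Zhu}. Otherwise the flat surface is the wrong place to linearize, and we follow the principle of Coron's return method \cite{Coron} in looking for a better one. Short capillary waves travel along the geodesics of the free surface. In Section~\ref{S:men} we construct a steady pressure, supported in $\omega$, which holds the liquid at rest under a slightly curved surface \emph{all} of whose geodesics meet $\omega$.

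\smallbreak
\textbf{Third step.} We prove that this equilibrium can be reached exactly from nearby states (Section~\ref{S:exact}). Observability comes from a multiplier identity like that of \cite{Alazard}, with the vector field $m(x)\partial_x$ replaced by a pseudo-differential operator, and from the compactness-uniqueness argument of \cite{BLR}. To pass to the quasilinear system we take the right-hand side of the equations as a new unknown. The theorem then follows by reversing time. The results of \cite{ABHK,Zhu} are not used.

\section{A stability inequality}\label{S:stab}

\begin{nota*}
We write $\langle\cdot,\cdot\rangle$ for the pairing of $L^2(\T^d)$ and $H^\sigma_0$ for the real elements of $H^\sigma(\T^d)$ with mean zero. For $j\in\R$ set
$$
Y^j=H_0^{1+\frac{3j}2}\times H_0^{\frac12+\frac{3j}2},
$$
with norm $\|\cdot\|_j$. Second components are always taken modulo constants. For $j\ge1$ let $\cO^j=\{(\eta,\psi)\in Y^j:\eta>-h\}$. A subset of $\cO^j$ is \emph{admissible} if it is bounded in $Y^j$ and $\eta+h$ has a positive lower bound on it. Finally
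$$
X(u)=\big(G(\eta)\psi,\,-g\eta-N(\eta)\psi+\kappa H(\eta)\big).
$$
\end{nota*}

To include impulses, we consider the slightly more general system
\begin{equation}\label{alpha}
\partial_tu=\alpha(t)X(u)-(0,P),
\end{equation}
where $\alpha\ge0$ is piecewise constant and $P$ is piecewise smooth in $t$ with values in $C^\infty(\T^d)$. Where $\alpha>0$ this is \eqref{WW} after a change of time scale. Where $\alpha=0$ the surface is frozen and only $\psi$ changes.

The aim of this section is to show that approximate solutions of \eqref{alpha} are close to exact ones, with a loss which is only polynomial in the size $\Lambda$ of the velocity.

\begin{prop}\label{P:stab}
For each integer $k\ge5$ there is an exponent $M=M(k)$ with the following property. Let $\cK$ be a set of states which is compact in $C^\infty$, and let $R>0$. Then there is a constant $C=C(k,\cK,R)$ such that the following holds for all $\Lambda\ge1$, $T>0$, $\alpha$ and $P$.

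Let $\bar u=(\bar\eta,\bar\psi)$ be a continuous, piecewise smooth curve of states such that
$$
(\bar\eta(t),\bar\psi(t)/\Lambda)\in\cK,\qquad \int_0^Tm\,dt\le R,\quad\text{where } m=\alpha\Lambda^2+\|(\Lambda\partial_t\bar\eta,\partial_t\bar\psi)\|_{k+1}.
$$
Let $u_0$ be a state, and set
$$
r=\partial_t\bar u-\alpha X(\bar u)+(0,P),\qquad e=\|u_0-\bar u(0)\|_k+\int_0^T\|r\|_k\,dt.
$$
If $C\Lambda^Me\le1$, then the solution of \eqref{alpha} with $u(0)=u_0$ exists on $[0,T]$ as a curve of states, and
$$
\sup_{[0,T]}\|u-\bar u\|_k\le C\Lambda^Me.
$$
\end{prop}

We shall use the following classical properties of $G(\eta)$. For (G1) and (G2) see \cite[Chapter~3 and Appendix~A]{Lannes}, whose proofs apply equally to $\T^d$. For (G3) see \cite[Chapters~7 and~12]{Taylor} and \cite[Chapter~2]{LM}.
\begin{enumerate}[(G1)]
\item For $s>2$ and $1/2\le\sigma\le s$, the map $\eta\mapsto G(\eta)$ is $C^\infty$ from $\{\eta\in H^s:\eta>-h\}$ to $\mathcal L(H^\sigma,H^{\sigma-1})$. The operator $G(\eta)$ is symmetric, $G(\eta)1=0$, and $\langle G(\eta)\psi,\psi\rangle^{1/2}$ is an equivalent norm on $H_0^{1/2}$. The constants in this equivalence, the map $G$ and each of its derivatives are bounded in terms of $\|\eta\|_{H^s}$ and $1/\min(\eta+h)$.
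\item The derivative of $G(\eta)\psi$ with respect to $\eta$, in the direction $\zeta$, is equal to $-G(\eta)(B\zeta)-\dv(V\zeta)$, where
$$
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta.
$$
\item For smooth $\eta$, $G(\eta)$ is a classical elliptic pseudo-differential operator with principal symbol $\lambda=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}\ge|\xi|$. The harmonic extension $\phi$ is defined for every distribution $\psi$ and has trace $\psi$. Over an open set where $\psi$ is smooth, $\phi$ is smooth up to the surface and \eqref{DN} holds.
\end{enumerate}

Since $d\le2$, multiplication maps $H^{\sigma+1}\times H^{\sigma+1}$ to $H^{\sigma+1/2}$ for $\sigma\ge0$. Hence (G1) shows that $X\colon\cO^{j+1}\to Y^j$ is $C^\infty$ for every real $j\ge0$. As $X$ is a polynomial of degree two in $\psi$, the derivatives of this map satisfy
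\begin{equation}\label{DX}
\|D^iX(u)\|\le C\Lambda^2\quad\text{when $(\eta,\psi/\Lambda)$ lies in an admissible subset of $\cO^{j+1}$.}
\end{equation}

Set $A(u)=DX(u)$ and $L(\eta)=g-\kappa DH(\eta)$. The latter is a positive symmetric elliptic differential operator of order two, which preserves functions of mean zero. We denote its principal symbol by $\ell$. For $v=(v_1,v_2)$ we use Alinhac's good unknown
$$
\zeta=v_1,\qquad\varphi=v_2-Bv_1.
$$
The derivative of \eqref{N} in the direction $v$ is $V\cdot\nabla v_2-BV\cdot\nabla v_1-B(Av)_1$. Together with (G2) this gives
\begin{equation}\label{lin}
\begin{aligned}
(Av)_1&=G\varphi-\dv(V\zeta),\\
(Av)_2-B(Av)_1&=-L\zeta-V\cdot\nabla\varphi-(V\cdot\nabla B)\zeta .
\end{aligned}
\end{equation}
Write $A(u)=A_0(\eta)+A_1(u)$ with $A_0v=(Gv_2,-Lv_1)$. For smooth $\eta$, the operator $A_0(\eta)$ is an isomorphism from $Y^{j+1}$ to $Y^j$ for all $j$. By \eqref{lin}, $A_1$ loses only one derivative:
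\begin{equation}\label{A1}
A_1\colon\cO^{k+1}\to\mathcal L(Y^{j+2/3},Y^j)\quad\text{is $C^\infty$ for }0\le j\le k-1,
\end{equation}
with bounds as in \eqref{DX}.

We need a lemma of Rellich type, which is proved in Appendix~\ref{A:Rellich}.

\begin{lemm}\label{L:Rellich}
Let $(\eta,0)$ range over an admissible subset of $\cO^3$. Let $K$ be a real pseudo-differential operator of order $1$ such that $K+K^*$ has order $0$. Then the quadratic forms
$$
\varphi\mapsto\langle G(\eta)\varphi,K\varphi\rangle,\qquad\zeta\mapsto\langle L(\eta)\zeta,K\zeta\rangle
$$
are bounded on $H^{1/2}$ and $H^1$ respectively, and are Lipschitz functions of $\eta\in H^{11/2}$. For $K=W\cdot\nabla$ or $K=\dv(W\,\cdot)$ with $W\in C^2$, their norms are at most $C\|W\|_{C^2}$.
\end{lemm}

The energy of the linearized system is
$$
|v|_u^2=\langle L(\eta)\zeta,\zeta\rangle+\langle G(\eta)\varphi,\varphi\rangle .
$$
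Set $\beta=\|\psi\|_{H^5}$. If $(\eta,0)$ lies in an admissible subset of $\cO^3$, then $\|B\|_{C^2}+\|V\|_{C^2}\le C\beta$, and therefore
\begin{equation}\label{norms}
|v|_u\le C(1+\beta)\|v\|_0,\qquad \|v\|_0\le C|v|_u+C\beta\|v_1\|_{H^{1/2}}\le C'(1+\beta)|v|_u .
\end{equation}
In the next lemma the curve $u$ need not solve any equation.

\begin{lemm}\label{L:energy}
Let $u$ be a continuous, piecewise $C^1$ curve in $\cO^3$, with $(\eta,0)$ in a fixed admissible set. Let $v$ be continuous in $Y^1$ and piecewise $C^1$ in $Y^0$, with $\partial_tv=\alpha A(u)v+F$. Then
$$
\Big|\frac{d}{dt}|v|_u^2\Big|\le C\mu|v|_u^2+2|v|_u|F|_u,
$$
where $\mu=\alpha(\beta+\beta^2)+(1+\beta)\|\partial_t\eta\|_{H^{11/2}}+\|\partial_t\psi\|_{H^5}$.
\end{lemm}

\begin{proof}
Set $a=\partial_tB+\alpha V\cdot\nabla B$. By (G1), $\|a\|_{C^1}\le C\mu$. By \eqref{lin},
\begin{equation}\label{good}
\begin{aligned}
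\partial_t\zeta&=\alpha\big(G\varphi-\dv(V\zeta)\big)+F_1,\\
\partial_t\varphi&=-\alpha\big(L\zeta+V\cdot\nabla\varphi\big)-a\zeta+F_2-BF_1 .
\end{aligned}
\end{equation}
When we differentiate $|v|_u^2$, the terms $\pm2\alpha\langle L\zeta,G\varphi\rangle$ cancel, and $F$ contributes at most $2|v|_u|F|_u$. What remains is
$$
\langle(\partial_tL)\zeta,\zeta\rangle+\langle(\partial_tG)\varphi,\varphi\rangle-2\langle G\varphi,a\zeta\rangle
-2\alpha\langle L\zeta,\dv(V\zeta)\rangle-2\alpha\langle G\varphi,V\cdot\nabla\varphi\rangle .
$$
The first three terms are $O(\mu|v|_u^2)$ by (G1), and the last two by Lemma~\ref{L:Rellich}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:stab}]
The constants $C$ and $M$ may increase from line to line, but $M$ depends only on $k$. Set
$$
v=u-\bar u,\quad z=X(u)-X(\bar u),\quad A=A(u),\quad\bar A=A(\bar u),\quad\bar A_0=A_0(\bar\eta).
$$
We work on an interval $[0,T']$ where $u$ exists, and assume that $e$ and $\cN=\sup_{[0,T']}\|v\|_k$ are at most $c/\Lambda$. For $c$ small, \eqref{DX} applies on the segment joining $\bar u$ to $u$ for $0\le j\le k-1$. We shall prove that
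\begin{equation}\label{boot}
\cN\le C\Lambda^M(e+\cN^2).
\end{equation}
After enlarging $C$ and $M$, the result follows from \eqref{boot} by a continuity argument and Proposition~\ref{P:Cauchy}.

We have $\partial_tv=\alpha z-r$, so
\begin{equation}\label{dtv}
\|\partial_tv\|_{k-1}\le Cm\|v\|_k+\|r\|_k .
\end{equation}
Hence the function $\mu$ of Lemma~\ref{L:energy} satisfies $\int\mu\,dt\le C$, both along $\bar u$ and along $u$.

\smallbreak
\emph{The low norm.} By Taylor's formula, $\partial_tv=\alpha\bar Av+F_0$ with $\|F_0\|_0\le Cm\cN^2+\|r\|_k$. Lemma~\ref{L:energy} and \eqref{norms} give $\|v\|_0\le C\Lambda^2(e+\cN^2)$. By interpolation, for every $\eps>0$,
\begin{equation}\label{low}
\|v\|_{k-1/3}\le\eps\|v\|_k+C\eps^{1-3k}\Lambda^2(e+\cN^2).
\end{equation}
Thus powers of $\Lambda$ are harmless in front of $\|v\|_{k-1/3}$.

\smallbreak
\emph{The high norm.} Set $w=A^{k-1}z$. Taylor's formula and \eqref{A1} give
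$$
\|w-\bar A^kv\|_0\le C\Lambda^M\cN^2,\qquad\|(\bar A^k-\bar A_0^k)v\|_0\le C\Lambda^M\|v\|_{k-1/3}.
$$
The first line of \eqref{lin} gives
$$
\|w_1\|_{H^{1/2}}\le C\Lambda\|A^{k-2}z\|_{2/3}\le C\Lambda^M\|v\|_{k-1/3}.
$$
Since $\cK$ is compact, $\|v\|_k\le C\|\bar A_0^kv\|_0$. Combining these bounds with \eqref{norms} and \eqref{low}, we obtain
\begin{equation}\label{coer}
\|v\|_k\le C|w|_u+C\Lambda^M(e+\cN^2).
\end{equation}

Next, $\partial_tz=A(\alpha z-r)+(A-\bar A)\partial_t\bar u$. Therefore $\partial_tw=\alpha Aw+F$ with
$$
F=\partial_t(A^{k-1})z+A^{k-1}(A-\bar A)\partial_t\bar u-A^kr .
$$
We linearize $F$ in $v$. By \eqref{DX} and the symmetry of $D^2X$,
$$
\|z-\bar Av\|_{k-1}\le C\Lambda^2\cN^2,\qquad\|(A-\bar A)\partial_t\bar u-(\partial_t\bar A)v\|_{k-1}\le C\Lambda^2m\cN^2 .
$$
In $\mathcal L(Y^{j+1},Y^j)$ with $0\le j\le k-2$, \eqref{DX} and \eqref{dtv} give
$$
\|A-\bar A\|\le C\Lambda^2\cN,\qquad\|\partial_tA-\partial_t\bar A\|\le C\Lambda^2(m\cN+\|r\|_k).
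$$
It follows that
$$
\|F-\partial_t(\bar A^k)v\|_0\le C\Lambda^M(m\cN^2+\|r\|_k).
$$
The operator $\bar A_0$ depends only on $\bar\eta$, and $\partial_t\bar\eta=O(m/\Lambda)$. Using \eqref{A1} again,
$$
\|\partial_t(\bar A_0^k)v\|_0\le C\Lambda^{-1}m\|v\|_k,\qquad\|\partial_t(\bar A^k-\bar A_0^k)v\|_0\le C\Lambda^Mm\|v\|_{k-1/3}.
$$
The factor $\Lambda^{-1}$ compensates exactly for the loss in $|F|_u\le C\Lambda\|F\|_0$. With \eqref{low} we find
$$
|F|_u\le Cm\|v\|_k+C\Lambda^M\big(m(e+\cN^2)+\|r\|_k\big).
$$
At time $0$ we have $|w|_u\le C\Lambda^Me$. Lemma~\ref{L:energy} and \eqref{coer} now yield
$$
\|v(t)\|_k\le C\Lambda^M(e+\cN^2)+C\int_0^tm\|v\|_k\,dt'.
$$
Since $\int m\,dt\le R$, Gronwall's lemma gives \eqref{boot}.
\end{proof}

\section{Approximate controllability}\label{S:app}

\begin{defi}
Let $u,\tilde u$ be states and $\tau\ge0$. We write $u\go{\tau}\tilde u$ if, for every $k$ and every $\eps>0$, there are $T\in(0,\tau+\eps)$ and $P\in C_c^\infty((0,T)\times\omega)$ such that the smooth solution of \eqref{WW} issued from $u$ exists on $[0,T]$ and ends within $\eps$ of $\tilde u$ in $Y^k$.
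\end{defi}

\begin{prop}\label{P:app}
For any two states $u,\tilde u$ and any $\tau>0$, one has $u\go{\tau}\tilde u$.
\end{prop}

Two properties of this relation will be used repeatedly. First, it is closed with respect to the target: if $u\go{\tau_n}u_n$, with $\tau_n\to\tau$ and $u_n\to\tilde u$ in $C^\infty$, then $u\go{\tau}\tilde u$. Second, it is transitive: if $u\go{\tau}u'$ and $u'\go{\tau'}u''$, then $u\go{\tau+\tau'}u''$. To see this, choose first a pressure which takes $u'$ close to $u''$. By Proposition~\ref{P:stab} with $\Lambda=\alpha=1$ and $r=0$, it does the same for all states near $u'$ in $Y^k$. Then choose a pressure which takes $u$ into this neighborhood.

We start with a single impulse.

\begin{lemm}\label{L:kick}
If $(\eta_0,\psi_0)$ is a state and $f\in C_c^\infty(\omega)$, then $(\eta_0,\psi_0)\go{0}(\eta_0,\psi_0+f)$.
\end{lemm}

\begin{proof}
Choose $\theta$ with $\theta(0)=0$, $\theta(1)=1$ and $\theta'\in C_c^\infty(0,1)$. Apply Proposition~\ref{P:stab} on $[0,1]$ with
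$$
\Lambda=1,\qquad\alpha=\eps,\qquad P=-\theta'f,\qquad\bar u=(\eta_0,\psi_0+\theta f).
$$
Here $r=-\eps X(\bar u)$, so $\|u(1)-\bar u(1)\|_k=O(\eps)$. The curve $u(t/\eps)$ solves \eqref{WW} on $[0,\eps]$ with the pressure $\eps^{-1}P(t/\eps)$.
\end{proof}

Two large opposite impulses produce the quadratic term.

\begin{lemm}\label{L:quad}
If $(\eta_0,\psi_0)$ is a state and $f\in C_c^\infty(\omega)$, then $(\eta_0,\psi_0)\go{0}(\eta_0,\psi_0-N(\eta_0)f)$.
\end{lemm}

\begin{proof}
Let $u_\Lambda$ be the solution with $P=0$ and initial value $(\eta_0,\psi_0+\Lambda f)$. We claim that for large $\Lambda$ it exists up to the time $\Lambda^{-2}$, and that in every $Y^k$
\begin{equation}\label{flight}
u_\Lambda(\Lambda^{-2})=\big(\eta_0,\ \psi_0+\Lambda f-N(\eta_0)f\big)+O(\Lambda^{-1}).
\end{equation}
Given this, Lemma~\ref{L:kick} applied with $\Lambda f$ and then with $-\Lambda f$ shows that
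$$
(\eta_0,\psi_0)\go{\Lambda^{-2}}u_\Lambda(\Lambda^{-2})-(0,\Lambda f),
$$
and we conclude by letting $\Lambda\to\infty$.

To prove the claim, set $\eps=1/\Lambda$, $\tau=\Lambda t$ and $\Psi=\psi/\Lambda$. The problem becomes
$$
\partial_\tau\eta=G(\eta)\Psi,\qquad\partial_\tau\Psi=-N(\eta)\Psi-\eps^2(g\eta-\kappa H(\eta)),
$$
with initial value $(\eta_0,f+\eps\psi_0)$. Let $(\eta^J,\Psi^J)$ be its formal power series solution in $\tau$, truncated after the term of degree $J\ge1$. This is a polynomial in $(\tau,\eps)$ with coefficients in $C^\infty(\T^d)$. For small $\tau$ it solves the equations up to an error $O(\tau^J)$ in $C^\infty$, uniformly in $\eps\in[0,1]$. Moreover
$$
\eta^J=\eta_0+O(\tau),\qquad\Psi^J=f+\eps\psi_0-\tau N(\eta_0)f+O(\eps\tau+\tau^2).
$$
Apply Proposition~\ref{P:stab} on $[0,\Lambda^{-2}]$, with $\alpha=1$, $P=0$ and $\bar u(t)=(\eta^J,\Lambda\Psi^J)(\Lambda t)$. We have $m=O(\Lambda^2)$, so $\cK$ and $R$ can be chosen independent of $\Lambda$. Also $r=O(\Lambda^{2-J})$, so $e=O(\Lambda^{-J})$. Since $M$ depends only on $k$, we may take $J\ge M+1$. Then $u_\Lambda$ exists on $[0,\Lambda^{-2}]$ for large $\Lambda$, and $\|u_\Lambda-\bar u\|_k=O(\Lambda^{-1})$. Evaluating at $\tau=\eps$ gives \eqref{flight}.
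\end{proof}

The next lemma will also be used in Section~\ref{S:exact}. Its second part follows from the first by the usual duality between unique continuation and Runge approximation.

\begin{lemm}\label{L:UC}
Let $\eta>-h$ be smooth and let $\omega_0\subset\T^d$ be a non-empty open set.

$i)$ If $\nu\in\mathcal D'(\T^d)$ and $\nu=G(\eta)\nu=0$ in $\omega_0$, then $\nu=0$.

$ii)$ The functions $G(\eta)f+\tilde f$, with $f,\tilde f\in C_c^\infty(\omega_0)$, are dense in $C^\infty(\T^d)$.
\end{lemm}

\begin{proof}
By (G3), the harmonic extension of $\nu$ is smooth up to the surface over $\omega_0$ and has zero Cauchy data there. Its extension by zero across this part of the surface is harmonic, hence analytic. So it vanishes in the connected fluid domain, and its trace $\nu$ is zero. This proves $i)$. By the symmetry of $G(\eta)$, a distribution which annihilates the functions in $ii)$ satisfies the assumptions of $i)$. The Hahn--Banach theorem gives $ii)$.
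\end{proof}

We can now remove the restriction on the support in Lemma~\ref{L:kick}.

\begin{lemm}\label{L:any}
If $(\eta,\psi)$ is a state and $q\in C^\infty(\T^d)$, then $(\eta,\psi)\go{0}(\eta,\psi+q)$.
\end{lemm}

\begin{proof}
Adding a constant to $q$ does not change the target, so we may assume that $q>0$. Choose $\theta\in C_c^\infty(\omega)$ equal to $1$ on a non-empty open set $\omega_0$. By Lemma~\ref{L:UC} there are $f_n,\tilde f_n\in C_c^\infty(\omega_0)$ such that
$$
G(\eta)f_n+\tilde f_n\to\sqrt{2(1+|\nabla\eta|^2)q}\quad\text{in }C^\infty(\T^d).
$$
Since $(1-\theta)\nabla f_n=0$ and $(1-\theta)\tilde f_n=0$, formula \eqref{N} gives
$$
-(1-\theta)N(\eta)f_n=(1-\theta)\frac{(G(\eta)f_n+\tilde f_n)^2}{2(1+|\nabla\eta|^2)}\to(1-\theta)q .
$$
Apply Lemma~\ref{L:quad} with $f_n$, and then Lemma~\ref{L:kick} with $\theta(q+N(\eta)f_n)$. We get
$$
(\eta,\psi)\go{0}\big(\eta,\ \psi+\theta q-(1-\theta)N(\eta)f_n\big),
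$$
and the right-hand side converges to $(\eta,\psi+q)$.
\end{proof}

It remains to move the surface. We follow a prescribed path by alternating free motion and small corrections of $\psi$.

\begin{proof}[Proof of Proposition~\ref{P:app}]
Let $\eta$ and $\tilde\eta$ be the two surfaces. For $t\in[0,\tau]$ define a smooth curve of states $\hat u=(\hat\eta,\hat\psi)$ by
$$
\hat\eta=\eta+\frac t\tau(\tilde\eta-\eta),\qquad\hat\psi=G(\hat\eta)^{-1}\partial_t\hat\eta .
$$
This makes sense because $\hat\eta>-h$ and $\partial_t\hat\eta$ has mean zero. By Lemma~\ref{L:any} it is enough to prove that $\hat u(0)\go{\tau}\hat u(\tau)$.

The first equation of \eqref{WW} holds along $\hat u$, so $\partial_t\hat u=X(\hat u)+(0,\partial_tF)$ for some smooth function $F$. Let $t_i=i\tau/n$. We build a curve $\bar u_n$ on $[0,2\tau]$ by joining, for $i=0,\dots,n-1$, two arcs of duration $\tau/n$ each:
\begin{itemize}
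\item the arc $\hat u(t)-(0,F(t)-F(t_i))$ for $t_i\le t\le t_{i+1}$, on which we set $\alpha=1$ and $P=0$;
\item the segment from its endpoint to $\hat u(t_{i+1})$, run at constant speed, on which we set $\alpha=0$ and $P=-(n/\tau)(F(t_{i+1})-F(t_i))$.
\end{itemize}
The residual $r$ is $O(1/n)$ in $C^\infty$ on the arcs of the first kind and vanishes on the others. Proposition~\ref{P:stab} applies with $\Lambda=1$ and with $\cK,R$ independent of $n$. So for large $n$ the solution $u_n$ of \eqref{alpha} issued from $\hat u(0)$ exists on $[0,2\tau]$, and $u_n(2\tau)\to\hat u(\tau)$ in $C^\infty$.

This solution consists of $n$ free motions, of total duration $\tau$, and of $n$ changes of $\psi$ at fixed $\eta$. By Lemma~\ref{L:any} and transitivity, $\hat u(0)\go{\tau}u_n(2\tau)$. Letting $n\to\infty$ completes the proof.
\end{proof}

\section{An equilibrium without trapped rays}\label{S:men}

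By a geodesic of the surface $y=\eta(x)$ we mean a unit speed geodesic $\R\to\T^d$ of the induced metric $dx^2+d\eta^2$.

\begin{prop}\label{P:men}
There exist a state $u_*=(\eta_*,0)$ and real functions $P_*,\chi\in C_c^\infty(\omega)$ such that $X(u_*)=(0,P_*)$ and every geodesic of the surface $y=\eta_*(x)$ meets $\{\chi\ne0\}$.
\end{prop}

For $d=1$ one can take $\eta_*=P_*=0$ and any $\chi\ne0$. In the rest of this section $d=2$. After a translation, $\omega$ contains the closure of the disc $D=\{|x|<r\}$ for some $r\in(0,1)$. We take $\chi=1$ on $D$, and we must make every geodesic meet $D$.

We first list the straight lines which avoid $D$. A line of irrational slope is dense. Any other line is a closed curve $\{n\cdot x\equiv c \bmod 2\pi\}$, with $n\in\Z^2$ primitive and $c\in[0,2\pi)$. Its distance to the origin is $\min(c,2\pi-c)/|n|$. If it avoids $D$, then $|n|\le\pi/r$ and $c\in[r,2\pi-r]$.

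Fix $\mathbf a\in\R^2$ with rationally independent coordinates. Let $n_1,\dots,n_J$ be the primitive vectors with $|n|\le\pi/r$ and $n\cdot\mathbf a>0$, numbered so that
\begin{equation}\label{order}
0<n_1\cdot\mathbf a<n_2\cdot\mathbf a<\dots<n_J\cdot\mathbf a .
\end{equation}
Let $e_j$ be a unit vector orthogonal to $n_j$, and let $\Gamma_j(c)=\{n_j\cdot x\equiv c\bmod2\pi\}$. This curve has length $2\pi|n_j|$; we denote its arclength measure by $ds$. Every line which avoids $D$ is one of the $\Gamma_j(c)$ with $c\in[r,2\pi-r]$.

Let $D'\subset D$ be a disc centered at the origin, so small that $|n_j\cdot x|<r/4$ on $D'$ for all $j$. For $f\in C_c^\infty(D')$ set
$$
\zeta_f=(g-\kappa\Delta)^{-1}f,\qquad W_j(c)=\int_{\Gamma_j(c)}(e_j\cdot\nabla\zeta_f)^2\,ds .
$$
The function $\zeta_f$ is the linearized equilibrium under the pressure $-f$. We shall see that $W_j'$ measures the transverse deflection of a geodesic close to $\Gamma_j(c)$. The point is to give it a sign, for all $j$ at the same time.

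\begin{lemm}\label{L:W}
There exists $f\in C_c^\infty(D')$ such that $W_j'<0$ on $[r,2\pi-r]$ for $j=1,\dots,J$.
\end{lemm}

\begin{proof}
Outside the support of $f$, the function $w=e_j\cdot\nabla\zeta_f$ satisfies $\kappa\Delta w=gw$, so $w^2$ is subharmonic. Hence $W_j$ is convex on $(r/4,2\pi-r/4)$, and it is enough to obtain
\begin{equation}\label{two}
W_j(2\pi-r)>W_j(2\pi-r/2),\qquad j=1,\dots,J.
\end{equation}
We argue by induction. Suppose that some $f$ satisfies these inequalities for all indices less than $j$. Set
$$
\Sigma=\Gamma_j(2\pi-r/2)\cup\bigcup_{i<j}\big(\Gamma_i(2\pi-r)\cup\Gamma_i(2\pi-r/2)\big),\qquad\Gamma=\Gamma_j(2\pi-r).
$$
We claim that there is no constant $C$ such that
\begin{equation}\label{no}
\|e_j\cdot\nabla\zeta_{\tilde f}\|_{L^2(\Gamma)}\le C\sup_\Sigma|\nabla\zeta_{\tilde f}|\quad\text{for all }\tilde f\in C_c^\infty(D').
\end{equation}
Given the claim, we can choose $\tilde f$ so that the supremum is as small, and the left-hand side as large, as we wish. Then $f+\tilde f$ satisfies \eqref{two} up to the index $j$.

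To prove the claim, consider the segment $\{t\mathbf a:0\le t\le(2\pi-r)/(n_j\cdot\mathbf a)\}$. Along it $n_j\cdot x$ stays in $[0,2\pi-r]$. By \eqref{order}, $n_i\cdot x$ stays in $[0,2\pi-r)$ for $i<j$. So its image in $\T^2$ avoids $\Sigma$ and joins the origin to a point $x_j\in\Gamma$. Consequently $x_j$ and $D'$ lie in the same connected component $\mathcal U$ of $\T^2\setminus\Sigma$.

Let $I\subset\Gamma\cap\mathcal U$ be a closed arc around $x_j$, so short that $\mathcal U\setminus I$ is connected. Let $\theta\ne0$ be a smooth function on $\Gamma$ supported in $I$. If \eqref{no} holds, the Hahn--Banach theorem gives a vector-valued measure $\nu$ on $\Sigma$ such that
$$
\int_\Gamma\theta\,e_j\cdot\nabla\zeta_{\tilde f}\,ds=\int_\Sigma\nabla\zeta_{\tilde f}\cdot d\nu\quad\text{for all }\tilde f\in C_c^\infty(D').
$$
This says that the distribution $\Theta=(g-\kappa\Delta)^{-1}\dv(\theta e_j\,ds-\nu)$ vanishes in $D'$. In $\mathcal U$ it satisfies $(g-\kappa\Delta)\Theta=\theta'\,ds$, where $\theta'$ is the derivative along $\Gamma$. So $\Theta$ is analytic in $\mathcal U\setminus I$, and therefore vanishes there. But $\theta'\,ds\in H^{-1}$, so $\Theta\in H^1_{loc}(\mathcal U)$, and hence $\Theta=0$ in all of $\mathcal U$. Thus $\theta'=0$, which is a contradiction.
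\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:men}]
Let $f$ be given by Lemma~\ref{L:W} and write $\zeta=\zeta_f$. For small $\eps$, the implicit function theorem in H\"older spaces gives a solution of
$$
g\eta_\eps-\kappa H(\eta_\eps)=\eps f,\qquad\eta_\eps=\eps\zeta+O(\eps^2)\text{ in }C^2 .
$$
It is smooth by elliptic regularity. Let $\eta_*$ be $\eta_\eps$ minus its mean, and let $P_*=-\eps f$. Then $u_*$ is a state and $X(u_*)=(0,P_*)$.

The geodesics satisfy
\begin{equation}\label{geo}
\ddot x=-\frac{\nabla^2\eta_\eps(\dot x,\dot x)}{1+|\nabla\eta_\eps|^2}\nabla\eta_\eps=-\eps^2\,\nabla^2\zeta(\dot x,\dot x)\nabla\zeta+O(\eps^3).
\end{equation}
Suppose that, for a sequence $\eps\to0$, there is a geodesic $x_\eps$ which never meets $D$. Every limit of time translates of these geodesics is a straight line avoiding $D$. So $(x_\eps(t),\dot x_\eps(t))$ is at distance $o(1)$, uniformly in $t\in\R$, from the union of the disjoint compact sets
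$$
\{(x,\pm e_j)\,:\,x\in\Gamma_j(c),\ r\le c\le2\pi-r\},
$$
one for each $j$ and each sign. By connectedness it stays near only one of them, and along a subsequence $j$ is fixed.

During a time $l=2\pi|n_j|$ the geodesic goes once around $\Gamma_j(c)$ with $c=n_j\cdot x_\eps(t)$, up to an error $o(1)$. Integrating \eqref{geo}, and then integrating by parts along this closed curve, we get
\begin{align*}
\eps^{-2}\,n_j\cdot\big(\dot x_\eps(t+l)-\dot x_\eps(t)\big)
&=-\int_{\Gamma_j(c)}(n_j\cdot\nabla\zeta)\,(e_j\cdot\nabla)^2\zeta\,ds+o(1)\\
&=\frac{|n_j|^2}2\,W_j'(c)+o(1),
\end{align*}
uniformly in $t$. For $\eps$ small, the right-hand side is less than a negative constant for all $t$. Then $n_j\cdot\dot x_\eps(il)\to-\infty$ as $i\to\infty$, which contradicts $|\dot x_\eps|\le1$. Hence every sufficiently small $\eps\ne0$ is suitable.
\end{proof}

\section{Exact controllability}\label{S:exact}

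Fix $u_*$, $P_*$ and $\chi$ as in Proposition~\ref{P:men}. Fix also $T>0$ and an even integer $k\ge6$, and set $\sigma=(3k+1)/2$, so that $Y^k=H_0^{\sigma+1/2}\times H_0^\sigma$. Constants may depend on all these data.

\begin{prop}\label{P:local}
There exists $\eps_0>0$ with the following property. For every state $u_0$ with $\|u_0-u_*\|_k\le\eps_0$ there is $p\in C^0([0,T];H^{\sigma-3/2})$, with $p(0)=p(T)=0$, such that \eqref{WW} with $P=P_*+\chi p$ has a solution $u\in C^0([0,T];\cO^{k-1})$ satisfying $u(0)=u_0$ and $u(T)=u_*$.
\end{prop}

Set
$$
Z(u)=X(u)-X(u_*),\qquad\cB p=(0,-\chi p).
$$
The equation is $\partial_tu=Z(u)+\cB p$, and so $z=Z(u)$ satisfies
\begin{equation}\label{z}
\partial_tz=A(u)(z+\cB p).
\end{equation}
There is no remainder term. We first study \eqref{z} as a linear equation, where $u$ is any smooth curve of states such that
\begin{equation}\label{delta}
\|u-u_*\|_k+\|\partial_tu\|_{k-1}\le\delta\quad\text{on }[0,T],
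\end{equation}
with $\delta$ small. The constants below do not depend on $\delta$ or on $u$.

A subscript $*$ denotes evaluation at $u_*$. In particular $A_*=A_0(\eta_*)$. For integers $0\le j\le k-1$ we have $A(u)=A_*+O(\delta)$ in $\mathcal L(Y^{j+1},Y^j)$, so $A(u)$ has a uniformly bounded inverse. By \eqref{lin}, we also have $A(u)=A_*+O(\delta)$ in $\mathcal L(Y^0,Y^{-1})$.

We give $Y^0$ the Hilbert norm $|\cdot|_{u_*}$, for which $A_*$ is skew-adjoint with domain $Y^1$. The operators $1\pm A(u(t))\colon Y^1\to Y^0$ are then invertible. The computation in Lemma~\ref{L:energy} shows that $\pm A(u(t))-C\delta$ is dissipative for $|\cdot|_{u(t)}$, and that this norm is Lipschitz in $t$. So $\pm A(u(t))$ are stable families of generators, with fixed domain $Y^1$ and $C^1$ dependence on $t$. By Kato's theorem (\cite{Kato}, \cite[Chapter~5, Theorem~4.8]{Pazy}), the equation $\partial_tv=A(u)v$ has an invertible propagator $U(t)\colon v(0)\mapsto v(t)$ on $Y^0$. Data in $Y^1$ give solutions in $C^0(Y^1)\cap C^1(Y^0)$. Lemma~\ref{L:energy} gives $|U(t)v|_{u_*}=(1+O(\delta))|v|_{u_*}$, and hence
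\begin{equation}\label{unit}
U(t)^{-1}=U(t)^*+O(\delta)\quad\text{in }\mathcal L(Y^0).
\end{equation}

Let $\cC\colon Y^0\to H^\sigma$ be the adjoint of $A_*^k\cB\colon H^\sigma\to Y^0$. Since $k$ is even and $A_*^2v=-(G_*L_*v_1,L_*G_*v_2)$,
\begin{equation}\label{C}
\cC v=\pm(1-\Delta)^{-\sigma}\big(\chi\,(G_*L_*)^{k/2}G_*v_2\big).
\end{equation}
In particular $\cC$ also maps $Y^{-1}$ to $H^{\sigma-3/2}$.

The geometry of the equilibrium is used only in the construction of the multiplier.

\begin{lemm}\label{L:mult}
There is a real pseudo-differential operator $K$ of order $1$, with $K+K^*$ of order $0$ and $K1=K^*1=0$, such that for some $c>0$ and all $v\in Y^1$,
$$
\langle v_2,KG_*v_2\rangle-\langle L_*v_1,Kv_1\rangle\ge c\|v\|_0^2-C\|\cC v\|_{H^\sigma}^2-C\|v\|_{-1/6}^2 .
$$
\end{lemm}

\begin{proof}
Let $J=(1+|\nabla\eta_*|^2)^{1/2}$, and let $\rho=(|\xi|^2-(\nabla\eta_*\cdot\xi)^2/J^2)^{1/2}$ be the length of the covector $\xi$ for the induced metric. The principal symbols of $G_*$ and $L_*$ are $\lambda=J\rho$ and $\ell=\kappa\rho^2/J$, so $\lambda\ell=\kappa\rho^3$. The Hamiltonian flow $\Phi_t$ of $\rho$ projects onto the geodesics. By Proposition~\ref{P:men} and compactness of $\{\rho=1\}$, there are $R,c_0>0$ such that
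$$
\frac1R\int_{-R}^R\chi^2\circ\Phi_t\,dt\ge c_0\quad\text{for }\xi\ne0 .
$$
Define
$$
b_0=\int_0^R\Big(1-\frac tR\Big)\big(\chi^2\circ\Phi_t-\chi^2\circ\Phi_{-t}\big)\,dt .
$$
This symbol is homogeneous of degree $0$ and odd in $\xi$. With the convention $\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$, an integration by parts in $t$ gives
$$
\{\rho,b_0\}=\frac1R\int_{-R}^R\chi^2\circ\Phi_t\,dt-2\chi^2\ge c_0-2\chi^2 .
$$
Set $b=-\frac4{3c_0}\rho b_0$ and $q=\frac12\{b,\log\ell\}-1$. Then $b$ is odd of degree $1$, $q$ is even of degree $0$, and
$$
\tfrac12\{b,\log(\lambda\ell)\}=\frac2{c_0}\{\rho,b_0\}\ge2-\frac4{c_0}\chi^2 .
$$
Let $K=K_1+K_0$, where $K_1$ is skew-adjoint with principal symbol $ib$ and $K_0$ is self-adjoint with principal symbol $q$. By the parity of the symbols, both can be chosen real. Composing them on each side with the projection onto functions of mean zero, we also arrange that $K1=K^*1=0$.

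The symmetric part of $-L_*K$ has order $2$ and principal symbol $\frac12\{b,\ell\}-q\ell=\ell$. The symmetric part of $KG_*$ has order $1$ and principal symbol
$$
\tfrac12\{b,\lambda\}+q\lambda=\lambda\big(\tfrac12\{b,\log(\lambda\ell)\}-1\big)\ge\lambda\Big(1-\frac4{c_0}\chi^2\Big).
$$
By \eqref{C}, $\|\cC v\|_{H^\sigma}^2=\langle Sv_2,v_2\rangle$, where $S$ has order $3k+2-2\sigma=1$ and its principal symbol is $\chi^2$ times a positive symbol. Hence the symmetric part of $KG_*+CS$ has a positive principal symbol for $C$ large. Since $Y^{-1/6}=H_0^{3/4}\times H_0^{1/4}$, the lemma follows from G{\aa}rding's inequality.
\end{proof}

We deduce an observability inequality which is uniform in the curve $u$.

\begin{lemm}\label{L:obs}
Let $I=[T/3,2T/3]$. If $\delta$ is small enough and \eqref{delta} holds, then
$$
\|v^0\|_0^2\le C\int_I\|\cC U(t)v^0\|_{H^\sigma}^2\,dt\quad\text{for all }v^0\in Y^0 .
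$$
\end{lemm}

\begin{proof}
By density we may take $v^0\in Y^1$. Let $v=U(t)v^0$. From \eqref{good},
\begin{align*}
\frac d{dt}\langle\varphi,K\zeta\rangle={}&\langle\varphi,KG(\eta)\varphi\rangle-\langle L(\eta)\zeta,K\zeta\rangle\\
&+\big\langle\varphi,\dv(VK\zeta)-K\dv(V\zeta)\big\rangle-\langle a\zeta,K\zeta\rangle .
\end{align*}
The liquid is at rest in the state $u_*$, so $B$, $V$ and $a$ are $O(\delta)$ in $C^2$, $C^2$ and $C^1$ respectively. By the commutator estimate \eqref{CM}, the second line is $O(\delta\|v\|_0^2)$. By Lemma~\ref{L:Rellich}, applied to $K^*$ and $K$, we may replace $\eta$ by $\eta_*$ and $(\zeta,\varphi)$ by $v$ in the first two terms on the right, with an error of the same size. Finally $|\langle\varphi,K\zeta\rangle|\le C\|v\|_{-1/6}^2$. Integrating over $I$ and using Lemma~\ref{L:mult}, we obtain for small $\delta$
\begin{equation}\label{weak}
\|v^0\|_0^2\le C\int_I\|\cC v\|_{H^\sigma}^2\,dt+C\sup_I\|v\|_{-1/6}^2 .
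\end{equation}

If the lemma is false, there are $\delta_n\to0$, curves $u_n$ satisfying \eqref{delta} with $\delta=\delta_n$, and solutions $v_n$ such that $\|v_n(0)\|_0=1$ and $\cC v_n\to0$ in $L^2(I;H^\sigma)$. The $v_n$ are bounded in $C^0(Y^0)\cap C^1(Y^{-1})$. So a subsequence converges in $C^0(Y^{-1/6})$ to a solution of $\partial_tv=A_*v$ with $\cC v=0$ on $I$. By \eqref{weak}, $v$ is not identically zero on $I$.

Set $\vartheta=(G_*L_*)^{k/2}G_*v_2$. This distribution depends smoothly on $t$ and satisfies $\partial_t^2\vartheta=-G_*L_*\vartheta$. For $t\in I$ it vanishes in $\{\chi\ne0\}$, by \eqref{C}. Since $L_*$ is a differential operator, both $L_*\vartheta$ and $G_*L_*\vartheta$ vanish there as well. Lemma~\ref{L:UC} gives $L_*\vartheta=0$. Now $L_*$ and $G_*$ are injective on distributions of mean zero, so $v_2=0$ on $I$. Then $L_*v_1=-\partial_tv_2=0$, and $v=0$ on $I$. This is a contradiction.
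\end{proof}

We now control \eqref{z} by a variant of the Hilbert uniqueness method \cite{Lions}. Conjugating by a power of $A(u)$ reduces the problem to the space $Y^0$.

\begin{lemm}\label{L:HUM}
If $\delta$ is small enough and \eqref{delta} holds, then for every $z_0\in Y^{k-1}$ there is a solution $(z,p)$ of \eqref{z} with $z(0)=z_0$, $z(T)=0$, $p(0)=p(T)=0$ and
$$
\sup_{[0,T]}\big(\|z\|_{k-1}+\|\partial_tz\|_{k-2}+\|p\|_{H^\sigma}+\|\partial_tp\|_{H^{\sigma-3/2}}\big)\le C\|z_0\|_{k-1}.
$$
\end{lemm}

\begin{proof}
Write $A=A(u(t))$ and $E=\partial_t(A^{k-1})A^{1-k}$. By \eqref{DX} and \eqref{delta},
$$
E=O(\delta)\text{ in }\mathcal L(Y^0),\qquad A^k\cB=\cC^*+O(\delta)\text{ in }\mathcal L(H^\sigma,Y^0).
$$
For a fixed $w\in Y^1$ we have $\partial_t(A^{1-k}Uw)=A^{2-k}Uw-A^{1-k}EUw$. By density this holds in $Y^{k-2}$ for all $w\in Y^0$. Therefore $z=A^{1-k}Uw(t)$ solves \eqref{z} as soon as $w$ solves the linear ordinary differential equation in $Y^0$
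$$
\partial_tw=U^{-1}EUw+U^{-1}A^k\cB p .
$$
We take $w(0)=A(u(0))^{k-1}z_0$.

Choose $\theta\in C_c^\infty(0,T)$ with $\theta\ge0$ and $\theta=1$ on $I$. We look for $p$ in the form $p=\theta\,\cC Uv^0$ with $v^0\in Y^0$. By \eqref{unit},
$$
w(T)=w(0)+\mathcal Gv^0+O\big(\delta\|w(0)\|_0+\delta\|v^0\|_0\big),\qquad\mathcal G=\int_0^T\theta\,U^*\cC^*\cC U\,dt,
$$
where the error is linear in $(w(0),v^0)$. By Lemma~\ref{L:obs}, $\mathcal G$ is bounded below by a positive constant independent of $\delta$. So for small $\delta$ there is a $v^0$ such that $w(T)=0$ and $\|v^0\|_0\le C\|z_0\|_{k-1}$. This bounds $z$ and $p$, and \eqref{z} bounds $\partial_tz$. Finally $\partial_t(Uv^0)=AUv^0$ is bounded in $Y^{-1}$, so $\partial_tp$ is bounded in $H^{\sigma-3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}]
By the inverse function theorem, $Z$ is a diffeomorphism from a small ball around $u_*$ in $Y^k$ onto a neighborhood of $0$ in $Y^{k-1}$. On this ball $A(u)$ is close to $A_*$ in $\mathcal L(Y^{j+1},Y^j)$, so the mean value formula gives
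\begin{equation}\label{inv}
\|u-\tilde u\|_{j+1}\le C\|Z(u)-Z(\tilde u)\|_j,\qquad j=k-2,\ k-1 .
\end{equation}
Let $\mathcal E=Y^{k-2}\times H^{\sigma-3/2}$. Let $\mathcal Q$ be the set of curves $(z,p)\colon[0,T]\to\mathcal E$ which are $\delta'$-Lipschitz, are bounded by $\delta'$ in $Y^{k-1}\times H^\sigma$, and satisfy $p(0)=p(T)=0$. It is a compact convex subset of $C^0([0,T];\mathcal E)$.

Fix $\delta$ as in Lemma~\ref{L:HUM}. By \eqref{inv} we can fix $\delta'$ so small that, for $(z,p)\in\mathcal Q$, the curve $u=Z^{-1}(z)$ satisfies $\|u-u_*\|_k\le\delta/2$ and is $\delta/2$-Lipschitz in $Y^{k-1}$. Define $\mathcal F(z,p)$ as the set of those $(\tilde z,\tilde p)\in\mathcal Q$ such that
$$
\tilde z(t)=Z(u_0)+\int_0^tA(u)(\tilde z+\cB\tilde p)\,dt'\quad\text{in }Y^{k-3},\qquad\tilde z(T)=0 .
$$
This set is convex. By \eqref{inv}, convergence in $\mathcal Q$ implies uniform convergence of $u$ in $Y^{k-1}$, and hence of $A(u)$ in $\mathcal L(Y^{k-2},Y^{k-3})$. So the graph of $\mathcal F$ is closed.

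The set $\mathcal F(z,p)$ is also non-empty if $\eps_0$ is small. Indeed, extend $u$ by constants outside $[0,T]$ and mollify $u-u_*$ in $t$ and $x$. This gives smooth curves which satisfy \eqref{delta} and converge to $u$ uniformly in $Y^{k-1}$. For each of them, Lemma~\ref{L:HUM} with $z_0=Z(u_0)$ provides a pair which lies in $\mathcal Q$ when $C\eps_0\le\delta'$. Any limit point of these pairs belongs to $\mathcal F(z,p)$.

By the Kakutani--Fan--Glicksberg theorem \cite{Glicksberg}, a set-valued map from a compact convex subset of a Banach space to itself, with closed graph and non-empty convex values, has a fixed point. Let $(z,p)\in\mathcal F(z,p)$ and $u=Z^{-1}(z)$. Then $u(0)=u_0$ and $u(T)=u_*$. Since $u$ is Lipschitz in $Y^{k-1}$, for almost every $t$
$$
A(u)\partial_tu=\partial_tz=A(u)(Z(u)+\cB p).
$$
As $A(u)$ is injective on $Y^{k-1}$, we conclude that $\partial_tu=X(u)-(0,P_*+\chi p)$.
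\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}]
Choose an even $k\ge6$ with $\sigma-3/2\ge s$, so that $Y^{k-1}\subset H^{s+1/2}\times H^s$. Let $\eps_0$ be given by Proposition~\ref{P:local} for the time $T/4$.

By Proposition~\ref{P:app}, a smooth pressure supported in $\omega$ takes $u_{in}$ to within $\eps_0/2$ of $u_*$ in $Y^k$, at some time $T_1<T/4$. Add to this pressure $\theta(t)P_*$, where $\theta$ is smooth, $0\le\theta\le1$, $\theta(T_1)=1$ and $\theta$ vanishes outside a short interval around $T_1$. By Proposition~\ref{P:stab}, if this interval is short enough, the state reached at time $T_1$ is still within $\eps_0$ of $u_*$.

Proposition~\ref{P:local} takes this state exactly to $u_*$ at time $T_1+T/4$. The steady pressure $P_*$ then keeps it there until the time $T/2$. The resulting pressure belongs to $C^0([0,T/2];H^s)$, is supported in $\omega$, and equals $P_*$ at the time $T/2$.

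Do the same starting from $(\eta_{final},-\psi_{final})$. The transformation
$$
(\eta,\psi,P)(t)\mapsto(\eta,-\psi,P)(T-t)
$$
preserves \eqref{WW} and fixes $(u_*,P_*)$. It turns this second trajectory into one which goes from $u_*$ to $u_{final}$ during $[T/2,T]$. Joining the two halves gives the required pressure and solution. Uniqueness is proved in Appendix~\ref{A:Cauchy}.
\end{proof}

\appendix

\section{}\label{A:Rellich}

Here we prove Lemma~\ref{L:Rellich}. We use the Calder\'on--Coifman--Meyer estimate \cite{CM}: if $K$ is a pseudo-differential operator of order $1$, then
\begin{equation}\label{CM}
\|[K,f]\|_{\mathcal L(L^2)}\le C\|f\|_{C^1}.
\end{equation}

Let $\varphi$ be smooth. Write its harmonic extension in the coordinates $(x,z)\in S=\T^d\times(-1,0)$ defined by $y=(1+z)\eta(x)+hz$, and call it $\phi$. In this appendix $\nabla=\nabla_{x,z}$. Green's formula reads
$$
\langle G(\eta)\varphi,\Theta|_{z=0}\rangle=\int_S\mathsf M\nabla\phi\cdot\nabla\Theta\,dx\,dz\quad\text{for all }\Theta\in H^1(S),
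$$
where $\mathsf M$ is a positive symmetric matrix depending smoothly on $(z,\eta,\nabla_x\eta)$. On an admissible set, $\mathsf M$ is uniformly positive, and is bounded and Lipschitz as a function of $\eta$ with values in $C^1(\overline S)$. By the Lax--Milgram lemma, the operator $\varphi\mapsto\phi$ is then bounded and Lipschitz in $\eta$ with values in $\mathcal L(H^{1/2},H^1(S))$.

Take $\Theta=K\phi$, with $K$ acting in the variable $x$. This is allowed because $\phi\in H^2(S)$. We obtain
$$
\langle G(\eta)\varphi,K\varphi\rangle=\frac12\int_S\big([\mathsf M,K]+(K+K^*)\mathsf M\big)\nabla\phi\cdot\nabla\phi+\int_S\mathsf M\nabla\phi\cdot[\nabla,K]\phi .
$$
The right-hand side is linear in $\mathsf M$ and quadratic in $\phi$. By \eqref{CM} it is bounded by $C\|\mathsf M\|_{C^1}\|\phi\|_{H^1(S)}^2$. This proves both the boundedness and the Lipschitz dependence. If $K=W\cdot\nabla_x$ or $K=\dv_x(W\,\cdot)$, the commutators and $K+K^*$ are given by the Leibniz rule, and $C$ can be replaced by $C\|W\|_{C^2}$.

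The operator $L(\eta)$ has the form $g-\dv_x(\mathsf M'\nabla_x\,\cdot)$, where the symmetric matrix $\mathsf M'$ depends smoothly on $\nabla_x\eta$. The same computation on $\T^d$ treats the second form.

\section{}\label{A:Cauchy}

Here we prove Proposition~\ref{P:Cauchy}. Two solutions of \eqref{WW} in $C^0(\cO^4)\cap C^1(Y^3)$ with the same pressure have a difference $v$ which satisfies $\partial_tv=A(u)v+F$, with $\|F\|_0\le C\|v\|_1^2\le C\|v\|_2\|v\|_0$. Lemma~\ref{L:energy} then gives uniqueness in this class, which contains the solutions of Theorem~\ref{T}.

For existence, let $\Pi$ be the projection on the frequencies $0<|\xi|\le n$, and consider the ordinary differential equation
\begin{equation}\label{Gal}
\partial_tu=\Pi\big(X(u)-(0,P)\big),\qquad u(0)=\Pi u_0 .
\end{equation}
We estimate $E_k=\sum_{j=0}^k\|\partial_t^ju\|_{k-j}$ uniformly in $n$. Let $k\ge5$. Below, $c$ and $C$ depend only on $k$, on bounds for $P$ and $E_{k-1}$, and on a lower bound for $\eta+h$.

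\smallbreak
\emph{Elliptic estimate.} For $\nu\in\{0,1/3\}$ and $v=\Pi v$ we have
\begin{equation}\label{ell}
\|v\|_{1+\nu}\le C\|\Pi A(u)v\|_\nu+C\|v\|_0 .
\end{equation}
Indeed, by \eqref{A1} it suffices to treat $A_0$. Since $\Pi$ commutes with $|D_x|$, the estimate for $A_0$ follows from G{\aa}rding's inequality for $\langle Gv_2,|D_x|^{3+3\nu}v_2\rangle$ and $\langle Lv_1,|D_x|^{3+3\nu}v_1\rangle$. For a fixed smooth $\eta$, the leading constant in that inequality depends only on lower bounds for $\lambda/|\xi|$ and $\ell/|\xi|^2$. By (G1) the inequality persists on a ball of fixed radius around $\eta$ in $H^4$. Finitely many such balls cover the surfaces of an admissible subset of $\cO^3$, so the constant in \eqref{ell} is uniform.

Given $j<k$, write $k-j=1+\nu+2b/3$ with $b$ a non-negative integer. Apply $\partial=\partial_t^j\partial_x^\gamma$ with $|\gamma|=b$ to \eqref{Gal}. This expresses $\Pi A(u)\partial u$ in terms of $\partial_t\partial u$, of $\partial P$, and of terms
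$$
\Pi D^iX(u)(\partial_1u,\dots,\partial_iu),\qquad i\ge2,\quad\partial_1\cdots\partial_i=\partial,
$$
in which each $\partial_l$ has positive order. In such a term, every factor is bounded in $Y^{1+\nu}$ by $E_{k-1}$, with at most one exception. The exception is bounded by $\|\partial_t^ju\|_{k-j-2/3}\le E_k^{1/3}E_{k-1}^{2/3}$. Hence \eqref{ell} gives
$$
\|\partial_t^ju\|_{k-j}\le C\big(\|\partial_t^{j+1}u\|_{k-j-1}+1+E_k^{1/3}\big).
$$
Combining these inequalities for $j=k-1,\dots,0$, we find
\begin{equation}\label{Ek}
E_k\le C(1+\|\partial_t^ku\|_0).
\end{equation}

\smallbreak
\emph{Energy estimate.} The function $v=\partial_t^ku$ satisfies $\partial_tv=\Pi A(u)v+F$. Apart from $\partial_t^kP$, the source $F$ consists of terms $\Pi D^iX(u)(\partial_t^{j_1}u,\dots,\partial_t^{j_i}u)$ with $i\ge2$, $j_l\ge1$ and $\sum j_l=k$. At most one $j_l$ equals $k-1$, so $\|F\|_0\le C(1+E_k)$.

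Because of the projection, we use the Hessian of the Hamiltonian,
$$
S_u(v,\tilde v)=\langle(Av)_1,\tilde v_2\rangle-\langle(Av)_2,\tilde v_1\rangle,
$$
which satisfies $S_u(v,\Pi Av)=0$. By \eqref{lin},
$$
S_u(v,\tilde v)=\langle L\zeta,\tilde\zeta\rangle+\langle G\varphi,\tilde\varphi\rangle+\langle\zeta,V\cdot\nabla\tilde\varphi\rangle+\langle\tilde\zeta,V\cdot\nabla\varphi\rangle+\langle(V\cdot\nabla B)\zeta,\tilde\zeta\rangle .
$$
So $S_u$ is symmetric, and both $S_u$ and its time derivative are bounded on $Y^0$. Moreover $\mathcal S=S_u(v,v)+C_1\|v_1\|_{L^2}^2\ge c\|v\|_0^2$ for a large constant $C_1$. Since $\|(Av)_1\|_{H^{-1/2}}\le C\|v\|_0$, we deduce from \eqref{Ek} that
$$
\frac{d\mathcal S}{dt}\le C(1+\mathcal S),\qquad E_k^2\le C(1+\mathcal S).
$$

Take first $k=5$. By \eqref{Gal}, $E_5(0)$ is bounded in terms of $P$, $\|u_0\|_5$ and $\min(\eta_0+h)$. Also $|dE_4/dt|\le E_5$, and $\|\partial_t\eta\|_{L^\infty}$ is controlled by $E_4$. A continuity argument therefore bounds $E_5$ and $1/(\eta+h)$ on a time interval which depends only on these data. By induction on $k$, every $E_k$ is bounded on the same interval, uniformly in $n$. A subsequence converges to a smooth solution of \eqref{WW}. Since $Y^5=H_0^{17/2}\times H_0^8$, the dependence of the time interval on the data gives the continuation criterion.

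\end{document}
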